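\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\parskip=\smallskipamount
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\hT}{\widehat{\mathcal T}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Int}{Int}

\begin{document}
\title{Bias versus Rank of Polynomials in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kaufman and Lovett proved that a degree-$d$ polynomial over $\F_p$ with bias at least $p^{-r}$ is a function of boundedly many of its derivatives. Their bound is of Ackermann type. We show that the optimal number of derivatives is $\Theta_d(r^{d-1})$, for all $d$ and $p$. We also show that if arbitrary polynomials of lower degree are allowed, then $r\log^{O_d(1)}r$ of them suffice, which is optimal up to the logarithmic factor. Bounds of this quality were known only for $p>d$. Both results carry over to the worst case to average case reduction for polynomials.
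\end{abstract}

\section{Introduction}

Let $\F=\F_p$ be a prime field and let $\omega=e^{2\pi i/p}$. We study how much structure a polynomial $P:\F^n\to\F$ must have if its values are not equidistributed. The derivative of $P$ in direction $a\in\F^n$ is $D_aP(x)=P(x+a)-P(x)$.

\begin{dfn}[bias and rank]
The \emph{bias} of $P$ is $\bias(P)=\E_{x\in\F^n}\,\omega^{P(x)}$. We write $\rank_{d-1}(P)$ for the least $c$ such that $P$ is a function of $c$ polynomials of degree at most $d-1$.
\end{dfn}

Green and Tao~\cite{GT} proved that large bias forces bounded rank when $d<p$. Kaufman and Lovett removed the restriction on the field.

\begin{thm}[\cite{KL}]\label{thm:KL}
If $\deg P\le d$ and $|\bias(P)|\ge\delta>0$, then $P$ is a function of $c$ derivatives $D_aP$, where $c$ depends only on $d,\delta,p$. In particular $\rank_{d-1}(P)\le c$.
\end{thm}

The proof iterates a regularity lemma, so $c$ is of Ackermann type. Bhowmick and Lovett~\cite{BL} showed that $c$ can be bounded in terms of $d$ and $\log_p(1/\delta)$ alone. Haramaty and Shpilka~\cite{HS} obtained good bounds on the rank in degrees three and four.

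Later progress came from multilinear forms. For these, Janzer~\cite{J} and Mili\'cevi\'c~\cite{M} proved polynomial bounds, Cohen and Moshkovitz~\cite{CM} a linear bound over large fields, and Moshkovitz and Zhu~\cite{MZ} a quasi-linear bound over all finite fields. Recently Chen and Ye~\cite{CY} proved a linear bound over all finite fields. This gives $\rank_{d-1}(P)=O_d(1+\log_p(1/\delta))$ when $p>d$.

The passage from multilinear forms to polynomials divides by $d!$, and the polynomials it produces are not derivatives of $P$. So it misses both features of Theorem~\ref{thm:KL}. To our knowledge, for general $d$ the regularity argument has remained the only source of bounds for the rank when $p\le d$, and for the number of derivatives over any field.

\subsection{Our Main Results}

Our first theorem gives the optimal bound in Theorem~\ref{thm:KL}, up to a factor depending only on $d$. Let $\mathcal Z_m$ be the space of polynomial functions on $\F^m$ of degree at most $d-1$ that vanish at $0$, and let $N_d(m)=\dim\mathcal Z_m$. For $d\ge2$ we have $\binom m{d-1}\le N_d(m)\le(m+1)^{d-1}$.

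\begin{thm}[The optimal number of derivatives]\label{thm:der}
Let $d\ge2$ and let $p$ be any prime.
\begin{enumerate}
\item If $\deg P\le d$ and $|\bias(P)|\ge p^{-r}$, then $P$ is a function of
\[
N_d\big(\lceil 2^{d-1}(r+2)\rceil\big)\le\big(2^{d-1}(r+3)\big)^{d-1}
\]
of its derivatives.
\item For every integer $r\ge1$ there is a polynomial of degree at most $d$ and bias $p^{-r}$ that is not a function of fewer than $N_d(r)$ linear combinations of its derivatives.
\end{enumerate}
\end{thm}

Our second theorem shows that the rank is much smaller than the number of derivatives needed. It also gives an explicit form for the function that computes $P$.

\begin{thm}[Near-linear rank in every characteristic]\label{thm:rank}
For every $d\ge2$ there is $C=C(d)$ such that the following holds for every prime $p$. If $\deg P\le d$ and $|\bias(P)|\ge p^{-r}$ with $r\ge2$, then
\[
P=\sum_{i=1}^sQ_iR_i+P',\qquad s\le Cr(\log_2 r)^C,
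\]
where $Q_i,R_i,P'$ have degree at most $d-1$ and $\deg Q_i+\deg R_i\le d$. In particular $\rank_{d-1}(P)\le2s+1$. If $p\nmid d$, one can take $s\le Cr\log_2r$.
\end{thm}

The worst case to average case reduction of~\cite{KL} inherits both bounds.

\begin{thm}[Worst case to average case]\label{thm:red}
Let $\deg P\le d$, let $g_1,\dots,g_c$ have degree at most $k$, and let $F:\F^c\to\F$ satisfy $|\bias(P-F(g_1,\dots,g_c))|\ge\delta>0$. Put $r=\log_p(1/\delta)+c/2+2$, $\ell=\max(d,k,2)$ and $N=\lfloor(2^{\ell-1}(r+3))^{\ell-1}\rfloor$. Then $P$ is a function of $N$ of its derivatives and $c(N+1)$ shifts $g_j(x+a)$. If $d\ge2$ and $k<d$, then $P$ also satisfies the conclusion of Theorem~\ref{thm:rank} with this $r$.
\end{thm}

\begin{proof}
By Parseval, the Fourier coefficients of $\omega^F$ have $\ell^1$ norm at most $p^{c/2}$. Hence some linear combination $g$ of the $g_j$ has $|\bias(P-g)|\ge\delta p^{-c/2}$. Apply Theorems~\ref{thm:der} and~\ref{thm:rank} to $P-g$.
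\end{proof}

\section{Significance of Results}

\paragraph{Computing a polynomial from random derivatives.}
The directions in Theorem~\ref{thm:der} can be chosen without looking at $P$. They are the images of fixed vectors under a random linear map, and they work with probability at least $1/2$. The second part of the theorem covers higher order derivatives too, since these are linear combinations of first derivatives.

\paragraph{Symmetric tensors in small characteristic.}
Let $\Gamma^a$ be the space of symmetric multilinear forms of order $a$. For $\alpha\in\Gamma^a$ and a set $A$ of $a$ vector variables, let $\alpha_A$ be $\alpha$ applied to those variables. The \emph{symmetric product} and, for $a\ge1$, the \emph{divided powers} are
\begin{equation}\label{eq:ops}
(\alpha*\beta)_S=\sum_{A\subseteq S,\ |A|=a}\alpha_A\beta_{S\setminus A},
\qquad
\gamma_k(\alpha)_S=\sum_{\{A_1,\dots,A_k\}}\alpha_{A_1}\cdots\alpha_{A_k}.
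\end{equation}
The second sum is over unordered partitions of $S$ into $k$ sets of size $a$. We call $\alpha*\beta$ \emph{reducible} if both factors have positive order. The \emph{partition rank} of a multilinear form is the least number of terms needed to write it as a sum of products of two multilinear forms on complementary nonempty sets of variables.

\begin{thm}[Symmetric decompositions]\label{thm:sym}
Let $d,r\ge2$ and let $T\in\Gamma^d$ be a form over $\F_p$ of partition rank at most $r$. Then $T$ is the sum of $O_d(r\log r)$ reducible forms and one form $\gamma_p(u)$ with $u\in\Gamma^{d/p}$. The last term is absent if $p\nmid d$.
\end{thm}

Tao and Ziegler~\cite{TZ} proved a qualitative theorem of this kind by regularization. The divided power is needed: it is the source of the counterexample $S_4$ over $\F_2$ discussed in~\cite{GT}.

\paragraph{What remains open.}
A sum of $t$ monomials of degree $d$ in disjoint variables has bias at least $p^{-t}$ and rank $\Omega_d(t)$ (see the end of Section~\ref{sec:bias}). So Theorem~\ref{thm:rank} is optimal up to its logarithmic factor. We do not know how to remove that factor when $p\le d$. It comes entirely from the requirement in Lemma~\ref{lem:kill} that the field be large.

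\subsection{Proof Overview}

\paragraph{Every coset sees the bias.}
For Theorem~\ref{thm:der} we show that a random subspace $H$ of dimension $O_d(r+1)$ has the following property: the average of $\omega^P$ over \emph{every} coset of $H$ is close to $\bias(P)$. The derivatives along $H$ determine $P$ on $x+H$ up to an additive constant, and the bias then determines the constant. The proof adapts Viola's induction for sums of small-bias generators~\cite{V}, carrying a maximum over cosets through it. This turns the approximation lemma of Bogdanov and Viola~\cite{BV} into an exact computation with no regularization.

\paragraph{Making a decomposition symmetric.}
For Theorem~\ref{thm:rank}, the $d$-th derivative $T$ of $P$ has small partition rank. Permuting the variables gives other decompositions of $T$, and we cannot average them. Instead we show that the relations between decompositions, the relations between those relations, and so on, all become trivial after adding $O(r)$ forms of lower order. Here we differentiate at a generic point, an idea used for ranks in~\cite{CM} and for polynomial rings in~\cite{ESS}. Homological algebra over the symmetric group then gives Theorem~\ref{thm:sym}. As in~\cite{MZ}, we pass to a field extension of logarithmic degree.

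\paragraph{Removing the divided power.}
The term $\gamma_p(u)$ corresponds to a higher base-$p$ digit of an integer-valued polynomial, as in the non-classical polynomials of~\cite{TZ}. We show that if $P$ is biased then so is $u$, and we decompose $u$ in turn.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:cosets} proves Theorem~\ref{thm:der} and is independent of the later sections. Section~\ref{sec:rel} studies relations between decompositions. Section~\ref{sec:sym} proves Theorem~\ref{thm:sym}, and Section~\ref{sec:bias} proves Theorem~\ref{thm:rank}.

\section{Preliminaries}\label{sec:prelim}

All implicit constants depend only on $d$. For $r\ge2$ we write $\Ot(r)$ for $O(r(\log_2r)^{O(1)})$. Given a field $K$ and a finite set $S$, let $\T_S$ be the space of multilinear forms on $(K^n)^S$. For disjoint $A,B$, multiplication identifies $\T_A\otimes\T_B$ with $\T_{A\cup B}$.

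The operations~\eqref{eq:ops} satisfy the usual identities of a divided power algebra:
\begin{gather*}
\gamma_k(\alpha+\beta)=\sum_{i=0}^k\gamma_i(\alpha)*\gamma_{k-i}(\beta),\qquad
\gamma_k(\alpha*\beta)=\alpha^{*k}*\gamma_k(\beta),\qquad
\gamma_k(c\alpha)=c^k\gamma_k(\alpha),\\
\gamma_i(\alpha)*\gamma_j(\alpha)=\binom{i+j}{i}\gamma_{i+j}(\alpha),\qquad
\gamma_k(\gamma_l(\alpha))=\frac{(kl)!}{k!\,(l!)^k}\,\gamma_{kl}(\alpha).
\end{gather*}
In characteristic $p$ they have three consequences for $2\le k\le d$.
\begin{itemize}
\item[(D1)] The form $\gamma_k(\alpha_1+\dots+\alpha_s)-\sum_i\gamma_k(\alpha_i)$ is a sum of $O(s)$ reducible forms.
\item[(D2)] If $\alpha$ is reducible, then so is $\gamma_k(\alpha)$.
\item[(D3)] If $k$ is not a power of $p$, then $\gamma_k(\alpha)$ is reducible. If it is, then $\gamma_k(\alpha)$ is a scalar multiple of $\gamma_p(\gamma_{k/p}(\alpha))$.
\end{itemize}

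We use one external theorem about ranks. The earlier bound of~\cite{MZ} could replace it at the cost of more logarithmic factors.

\begin{thm}[{\cite[Theorem 1.1]{CY}}]\label{thm:CY}
A multilinear form $T$ of order $k\ge2$ over $\F_p$ has partition rank at most $C_k\log_p(1/\bias(T))$, where $C_k$ depends only on $k$.
\end{thm}

\section{Equidistribution on all cosets: proof of Theorem~\ref{thm:der}}\label{sec:cosets}

For a linear map $L:\F^m\to\F^n$ put
\[
A_LP(x)=\E_{h\in\F^m}\,\omega^{P(x+Lh)},\qquad
\err(P,L)=\max_{x\in\F^n}|A_LP(x)-\bias(P)|.
\]
We will use the identity $\E_u\bias(D_uP)=|\bias(P)|^2$, where $u$ is uniform in $\F^n$.

\begin{lemma}\label{lem:step}
For all $P$ and $L$ we have $|\bias(P)|\cdot\err(P,L)\le\E_u\err(D_uP,L)$.
\end{lemma}

\begin{proof}
Let $\mu=\bias(P)$. The point $x+Lh+u$ is uniform for all $x$ and $h$, so
\[
\mu\,\overline{A_LP(x)}=\E_{u,h}\,\omega^{P(x+Lh+u)-P(x+Lh)}=\E_u\,A_L(D_uP)(x).
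\]
Subtract $|\mu|^2=\E_u\bias(D_uP)$ and take absolute values.
\end{proof}

\begin{lemma}[Every coset sees the bias]\label{lem:cosets}
Let $d\ge1$ and $\deg P\le d$. If $L:\F^m\to\F^n$ is a uniformly random linear map, then
\[
\E_L\err(P,L)\le4p^{-(m-d+1)/2^{d-1}}.
\]
\end{lemma}

\begin{proof}
Suppose $d=1$. The error is $0$ unless the linear part of $P$ is nonzero and vanishes on the image of $L$. This has probability at most $p^{-m}$, and the error is then $1$.

Now let $d\ge2$. We may assume $m\ge d$, since the error is at most $2$. Put $\mu=\bias(P)$ and $\theta=p^{-(m-d+1)/2^{d-2}}$. By induction, a polynomial of degree at most $d-1$ has expected error at most $4\theta$ in dimension $m-1$, and also in dimension $m$. We have
\[
|A_LP(x)|^2=\E_{a\in\F^m}\,A_L(D_{La}P)(x).
\]
Fix $a\ne0$, and let $L'$ be the restriction of $L$ to a fixed complement of $\F a$. The average $A_L(D_{La}P)(x)$ is an average of values of $A_{L'}(D_{La}P)$. So for every $x$ it is within $\err(D_{La}P,L')$ of $\bias(D_{La}P)$. Moreover $La$ and $L'$ are uniform and independent. Bounding the term $a=0$ by $1$, we get
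\[
\E_L\max_x|A_LP(x)|^2\le p^{-m}+|\mu|^2+4\theta.
\]
Every complex number $A$ satisfies $|A-\mu|^2\le|A|^2-|\mu|^2+2|\mu||A-\mu|$. Together with Lemma~\ref{lem:step}, this gives
\[
\E_L\err(P,L)^2\le p^{-m}+4\theta+8\theta\le16\theta.
\]
The lemma follows by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:der}]
(1) Let $\delta=p^{-r}$, $\mu=\bias(P)$ and $m=\lceil2^{d-1}(r+2)\rceil$. Then $(m-d+2)/2^{d-2}\ge2r+3$. By Lemma~\ref{lem:step}, and by Lemma~\ref{lem:cosets} in degree $d-1$,
\[
\E_L\err(P,L)\le4p^{-2r-3}/\delta\le\delta/p.
\]
So $\err(P,L)<2\delta/p$ with probability at least $1/2$. Fix such an $L$. Choose $N=N_d(m)$ points $h_1,\dots,h_N\in\F^m$ at which no nonzero element of $\mathcal Z_m$ vanishes simultaneously.

Suppose that $D_{Lh_i}P(x)=D_{Lh_i}P(x')$ for all $i$, and put $c=P(x')-P(x)$. The function
\[
h\mapsto P(x'+Lh)-P(x+Lh)-c
\]
belongs to $\mathcal Z_m$ and vanishes at every $h_i$, so it is zero. Hence $A_LP(x')=\omega^cA_LP(x)$, and
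\[
\delta\,|\omega^c-1|\le|\omega^c\mu-\mu|\le2\err(P,L)<4\delta/p.
\]
If $c\neq0$ then $|\omega^c-1|\ge2\sin(\pi/p)\ge4/p$. Therefore $c=0$, and $P$ is a function of the $N$ derivatives $D_{Lh_i}P$.

(2) Define $P(t,z)=z(t)$ on $\F^r\times\mathcal Z_r$. Its degree is at most $d$. For $t\neq0$ it is a nonzero linear function of $z$, and for $t=0$ it vanishes. So its bias is $p^{-r}$. Its derivatives are
\[
D_{(a,w)}P(t,z)=z(t+a)-z(t)+w(t+a).
\]
To a linear combination $q=\sum_ic_iD_{(a_i,w_i)}P$ associate the functional $\lambda_q(y)=\sum_ic_iy(a_i)$ on $\mathcal Z_r$. Given fewer than $N_d(r)$ such combinations, choose $y\ne0$ in the kernel of all their functionals. Choose $t$ with $y(-t)\ne0$, and define $z\in\mathcal Z_r$ by $z(v)=y(v-t)-y(-t)$. Then $q(t,z)-q(t,0)=\lambda_q(y)=0$ for each given $q$. But $P(t,z)=-y(-t)\ne0=P(t,0)$.
\end{proof}

\section{Relations between decompositions}\label{sec:rel}

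Fix a set $S$ with $|S|\le d$. A \emph{system} $U$ consists of a subspace $U_A\subseteq\T_A$ for each nonempty $A\subseteq S$. Its \emph{size} is $\max_A\dim U_A$. A family of sets is \emph{laminar} if any two members are nested or disjoint.

\begin{dfn}[The algebra of a system]
Take anticommuting symbols $\xi_A$ of degree one, and write $\xi_\Sigma$ for their product over a family $\Sigma$, in some fixed order. For $B\subseteq S$ put
\[
R(U)_B=\bigoplus_\Sigma\Big(\bigcap_{A\in\Sigma}U_A\otimes\T_{B\setminus A}\Big)\xi_\Sigma,
\]
where $\Sigma$ ranges over laminar families of nonempty subsets of $B$. The empty family contributes $\T_B$. Elements of $R(U)_B$ are said to have \emph{support} $B$, and elements with disjoint supports are multiplied in the obvious way. The boundary $\partial$ is the derivation of degree $-1$ that kills forms and satisfies $\partial\xi_A=1$.
\end{dfn}

Each $R(U)_B$ is a chain complex in degrees $0,\dots,2d$. A chain of degree one is a partition rank decomposition of its boundary (if $U_B=0$), and a cycle of degree one is a relation between such decompositions.

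Let $W_A\subseteq R(U)_A$ be the sum of the terms with $A\in\Sigma$. If $U$ has size at most $r$, then $\dim W_A=O(r)$. We use two properties.
\begin{itemize}
\item[(R1)] Sorting laminar families by their maximal members gives
\[
R(U)_B=\bigoplus_{\{A_1,\dots,A_k\}}\T_{B\setminus\bigcup A_i}\otimes W_{A_1}\otimes\dots\otimes W_{A_k},
\]
summed over families of disjoint nonempty subsets of $B$. So, ignoring $\partial$, the algebra $R(U)$ is free graded-commutative over $\T$ on the spaces $W_A$.
\item[(R2)] If all coefficients of $\rho\in R(U)_A$ lie in $U_A$, then $\xi_A\rho\in R(U)_A$ and $\partial(\xi_A\rho)=\rho-\xi_A\partial\rho$. Hence any cycle in $R(U)_A$, even of degree zero, becomes a boundary after adding $O(1)$ forms to $U_A$.
\end{itemize}

The main lemma of this section turns all cycles of positive degree into boundaries at once, using only forms with smaller support.

\begin{lemma}[Relations become trivial]\label{lem:kill}
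There is $C=C(d)$ with the following property. Let $r\ge2$, let $|K|\ge r^C$, and let $U$ be a system over $K$ of size at most $r$ with $U_S=0$. Then there is a system $U'\supseteq U$ of size at most $Cr$, with $U'_S=0$, such that every cycle of positive degree in $R(U)_S$ is a boundary in $R(U')_S$.
\end{lemma}

We first prove a simpler statement about modules.

\begin{lemma}\label{lem:module}
Let $M$ be a differential graded $R(U)$-module. Suppose that, ignoring $\partial$, it is free on at most $r$ homogeneous elements of degrees in $[0,2d]$, each supported on a nonempty proper subset of $S$. Then any given cycle in $M_S$ is a boundary in $(R(U')\otimes_{R(U)}M)_S$, for some $U'$ obtained by adding $O(r)$ forms to $U$. Forms are added only on complements of supports of basis elements.
\end{lemma}

\begin{proof}
Sort the basis into $O(1)$ layers, first by size of support and then by degree. The boundary of a basis element involves only earlier layers. Write the cycle as $\sum_\nu\rho_\nu\nu$, and consider the last layer that occurs. For $\nu$ in this layer, the coefficient of $\nu$ in the boundary is $\partial\rho_\nu$. So $\rho_\nu$ is a cycle, supported on the nonempty complement of the support of $\nu$.

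By (R2), after adding $O(r)$ forms we have $\rho_\nu=\partial\sigma_\nu$ for all these $\nu$. Subtracting $\partial(\sum\sigma_\nu\nu)$ removes the layer. Repeat with the remaining layers.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kill}]
We first allow ourselves to adjoin variables to the field, and specialize them at the end. We prove the following statement by induction on $|S|$.

\begin{quote}
$(*)_S$ Let $E$ be a rational function field over $K$, and let $U$ be a system over $E$ of size at most $r$ with $U_S=0$. Let $z_1,\dots,z_N\in R(U)_S$ be any number of cycles of the same positive degree. Then, after adjoining variables to $E$, there are a system $U'\supseteq U$ of size $O(r)$ with $U'_S=0$, and chains $b_j\in R(U')_S$ with $\partial b_j=z_j$.
\end{quote}
If $|S|=1$, there is nothing in positive degree.

\emph{Step 1: $(*)_S$ implies the same statement with the conditions $U_S=0$ and $U'_S=0$ both dropped.}
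Choose $O(r)$ of the $z_j$ whose $W_S$-components span those of all the $z_j$. By (R2) they become boundaries after adding $O(r)$ forms. Subtracting linear combinations of them from the other $z_j$ leaves cycles with no $W_S$-component, and $(*)_S$ applies to these.

\emph{Step 2: one cycle.}
Let $|S|\ge2$, fix $v\in S$, and let $z\in R(U)_S$ be a cycle of positive degree. Let $U^\circ$ be $U$ with $U_A$ replaced by $0$ whenever $v\in A$. For $B\ni v$, property (R1) gives
\[
R(U)_B=\big(R(U^\circ)_{B\setminus v}\otimes\T_{\{v\}}\big)\ \oplus\bigoplus_{v\in A\subseteq B}R(U^\circ)_{B\setminus A}\otimes W_A .
\]
The first summand is a subcomplex. The quotients by these subcomplexes form an $R(U^\circ)$-module that is free on the spaces $W_A$ with $v\in A\subsetneq S$.

Apply Lemma~\ref{lem:module} to the image of $z$ and lift the resulting chain. After enlarging $U$ to $U'$ and subtracting a boundary, $z$ lies in $R(U')_{S\setminus v}\otimes\T_{\{v\}}$. Expanding in a basis of $\T_{\{v\}}$ gives $n$ cycles of positive degree in $R(U')_{S\setminus v}$. By induction and Step~1, they all become boundaries after one more enlargement. This proves $(*)_S$ for $N=1$.

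\emph{Step 3: many cycles.}
Adjoin variables $\lambda_1,\dots,\lambda_N$ and put $z=\sum_j\lambda_jz_j$. Step~2 gives a field $E'\supseteq E(\lambda)$, a system $U'$, and a chain $b$ with $\partial b=z$. Write $R=R(U)\otimes_EE'$ and $R'=R(U')$. Choose homogeneous bases over $E$ of the spaces $W_A$ of $U$. Extend them, by new homogeneous elements $w_1,\dots,w_t$ with $t=O(r)$, to bases of the corresponding spaces of $U'$.

By (R1), each element of $R'$ is uniquely a combination of products of basis elements, with forms as coefficients. Let $\nabla_j$ differentiate the entries of these forms with respect to $\lambda_j$. This is a derivation of $R'$, and $\nabla_jz=z_j$. The commutator
\[
\theta_j=\nabla_j\partial-\partial\nabla_j
\]
is a derivation of degree $-1$. It vanishes on $R$ and satisfies $\theta_j\partial=-\partial\theta_j$.

Let $\Omega$ be the module of differentials of $R'$ over $R$. This is the free $R'$-module on symbols $\dd w_1,\dots,\dd w_t$. It comes with the derivation $\dd:R'\to\Omega$ that vanishes on $R$, and its boundary is determined by $\partial\dd=\dd\partial$. We can factor $\theta_j=\hat\theta_j\dd$, where $\hat\theta_j:\Omega\to R'$ is $R'$-linear with the usual sign rule and anticommutes with $\partial$.

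Since $\partial b=z\in R$, the element $\dd b$ is a cycle, and it does not depend on $j$. Lemma~\ref{lem:module} gives one enlargement $U''$ and one element $m\in R(U'')\otimes_{R'}\Omega$ with $\partial m=\dd b$. Extend each $\hat\theta_j$ linearly over $R(U'')$. Then for every $j$,
\[
z_j=\nabla_j\partial b=\partial\nabla_jb+\hat\theta_j\dd b=\partial\big(\nabla_jb-\hat\theta_jm\big).
\]
Only proper subsets of $S$ were used in the enlargements, so this proves $(*)_S$.

\emph{Step 4: specialization.}
Say that an array of rational functions has \emph{height} at most $H\geq1$ if its entries can be written over one common denominator, with the numerators and the denominator of degree at most $H$. The construction above, including its recursive calls, consists of $O(1)$ operations on arrays of three kinds:
\begin{itemize}
\item adding, multiplying or contracting two arrays;
\item forming the array of partial derivatives of an array;
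\item inverting a nonsingular submatrix of order $O(r)$.
\end{itemize}
Indeed, the third operation gives coordinates on, and a projection $\pi_A$ onto, each $U_A$. A basis of $W_A$ is then found from the kernels of matrices with $O(r)$ columns. Expansions as in (R1), and the linear combinations in Step~1, are found by taking coordinates in spaces of dimension $O(r)$. The indices ranging over $[n]$ or $[N]$ are only array indices.

Each operation multiplies the height by at most $r^{O(1)}$, by Cramer's rule in the third case. Apply $(*)_S$ with $E=K$ to a basis of the cycles in each positive degree. The resulting bases of $U'$, the projections $\pi_A$ onto its spaces, and the chains $b_j$ all have height $r^{O(1)}$.

The product of their denominators is a nonzero polynomial of degree $r^{O(1)}$. If $C$ is large, it is nonzero at some point with coordinates in $K$. Specialize there, and let $U'_A$ be the image of the specialized $\pi_A$, which has dimension $O(r)$. The identities $\partial b_j=z_j$ are preserved. So are the inclusion $U\subseteq U'$ and the memberships $b_j\in R(U')_S$, since they say that certain forms are fixed by the $\pi_A$.
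\end{proof}

\section{Symmetric decompositions: proof of Theorem~\ref{thm:sym}}\label{sec:sym}

In this section an \emph{algebra} $Y$ assigns a chain complex $Y_S$ to every set $S$ with $|S|\le d$. It has associative, graded-commutative products $Y_A\otimes Y_B\to Y_{A\sqcup B}$ obeying the Leibniz rule. All of this structure, and all maps of algebras, must be compatible with bijections of sets. (These are twisted commutative algebras, see~\cite{SS}.) In particular the symmetric group $S_k$ acts on $Y_{[k]}$. Recall that free $K[S_k]$-modules are injective.

A \emph{symmetric system} is given by an $S_k$-invariant subspace $U_{[k]}\subseteq\T_{[k]}$ for each $k$, transported to all sets of size $k$. It has \emph{order at most $k$} if $U_A=0$ for $|A|>k$. For such a system $R(U)$ is an algebra. Any system is contained in a symmetric one of the same order whose size is larger by a factor $O(1)$.

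We will map $R(U)$ to an algebra on which the symmetric groups act freely. Let $\hT_S$ be the space of functions from the linear orders on $S$ to $\T_S$, with product
\[
(xy)(\pi)=x(\pi|_A)\,y(\pi|_B)\qquad(x\in\hT_A,\ y\in\hT_B).
\]
This is an algebra in degree zero. It contains $\T$ as the constant functions, and $\hT_{[k]}$ is a free $K[S_k]$-module.

\begin{lemma}[The target algebra]\label{lem:target}
For every list $\mathbf y=(y_1,\dots,y_s)$ with $y_i\in\hT_{[a_i]}$ and $a_i\ge1$, there is an algebra $Y(\mathbf y)$ in nonnegative degrees with the following properties.
\begin{enumerate}
\item Its part of degree zero is $\hT$, and every $y_i$ is a boundary. Extending the list gives a larger algebra.
\item $Y(\mathbf y)_{[k]}$ is a complex of free $K[S_k]$-modules.
\item There are $u_i\in\Gamma^{a_i}$ such that every $T\in\Gamma^d$ that is the boundary of an $S_d$-invariant chain can be written as
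\[
T=\sum_{i=1}^s\ \sum_{1\le k\le d/a_i}\gamma_k(u_i)*\beta_{i,k},\qquad\beta_{i,k}\in\Gamma^{d-ka_i}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\ge1$, let $G^a_S$ have as a basis the words $(\iota_1|\cdots|\iota_k)$, where $\iota_j:[a]\to A_j$ are bijections and $A_1,\dots,A_k$ partition $S$. With the shuffle product of words, $G^a$ is an algebra in degree zero. The space $G^a_{[ka]}$ is the regular representation of $S_{ka}$. Write $G^a_+$ for the span of the nonempty words.

Given $y\in\hT_{[a]}$, define $f_y:G^a\to\hT$ by
\[
f_y(\iota_1|\cdots|\iota_k)(\pi)=
\begin{cases}
\prod_j(\iota_jy)(\pi|_{A_j})&\text{if }\min_\pi A_1<_\pi\dots<_\pi\min_\pi A_k,\\
0&\text{otherwise,}
\end{cases}
\]
where $\iota_jy\in\hT_{A_j}$ is $y$ transported along $\iota_j$. If two words each satisfy the condition on minima, exactly one of their shuffles does, and otherwise none does. So $f_y$ is a map of algebras.

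Start with $\hT$. For each $y_i$ in turn, replace the current algebra $Y$ by the bar construction
\[
\bigoplus_{l\ge0}Y\otimes(G^{a_i}_+)^{\otimes l}
\]
for the map $f_{y_i}:G^{a_i}\to Y$. Here tensor products are summed over all ways of dividing the support among the factors, and each factor $G^{a_i}_+$ raises the degree by one. With the bar differential and the shuffle product, this is again a graded-commutative algebra~\cite[Chapter X]{Mac}. Let $Y(\mathbf y)$ be the result.

Its part of degree one is $\bigoplus_i\hT\otimes G^{a_i}_+$, with $\partial(x\otimes g)=x\,f_{y_i}(g)$. This gives (1). Property (2) holds because each summand is induced from a free module over a product of symmetric groups.

For (3), define $*$ and $\gamma_k$ on the invariant elements of $\hT$ by the formulas~\eqref{eq:ops}. The invariants of $G^{a_i}_{[ka_i]}$ are spanned by the sum of all words. The map $f_{y_i}$ sends this sum to $\gamma_k(\hat u_i)$, where $\hat u_i=\sum_{\sigma\in S_{a_i}}\sigma y_i$. An invariant of $(\hT\otimes G_+^{a_i})_{[d]}$ is determined by one component for each $k$, and this component lies in the tensor product of the two spaces of invariants. Hence
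\begin{equation}\label{eq:hat}
T=\sum_{i,k}\gamma_k(\hat u_i)*\hat\beta_{i,k}
\end{equation}
for some invariant elements $\hat\beta_{i,k}$ of $\hT$.

Let $e_1,\dots,e_n$ be the standard basis of $K^n$. For an invariant $x\in\hT_{[a]}$, define a form $\Psi x$ by
\[
(\Psi x)(e_{j_1},\dots,e_{j_a})=x(\pi)(e_{j_1},\dots,e_{j_a}),
\]
where $\pi$ is any order on $[a]$ along which the indices $j_1,\dots,j_a$ are nondecreasing. Since $x$ is invariant, the choice of $\pi$ does not matter and $\Psi x$ is symmetric. An order that sorts the indices also sorts them on every subset, so $\Psi$ respects $*$ and $\gamma_k$. Finally $\Psi T=T$. Applying $\Psi$ to~\eqref{eq:hat} proves (3), with $u_i=\Psi\hat u_i$.
\end{proof}

From now on we assume $|K|\ge r^{C'}$, where $r\geq2$ and $C'=C'(d)$ is large enough for $O(1)$ applications of Lemma~\ref{lem:kill} to systems of size $O(r)$. The next proof is a form of Kelly's lemma on maps that vanish in homology~\cite{Kel}.

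\begin{lemma}\label{lem:ghost}
Let $1\le k\le d$, and let $U$ be a symmetric system of order at most $k-1$ and size $O(r)$. There is a symmetric system $U^+\supseteq U$ of order at most $k-1$ and size $O(r)$ with the following property. Let $g$ be an equivariant chain map from $R(U^+)_{[k]}$ to a complex of free $K[S_k]$-modules. Then on $R(U)_{[k]}$ we have
\[
g=g'+\partial h+h\partial,
\]
where $h$ and $g'$ are equivariant, and $g'$ vanishes in positive degrees and on boundaries.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:kill} with $S=[k]$ and symmetrize, $2d$ times in succession. This gives systems $U=U^0\subseteq\dots\subseteq U^{2d}=U^+$. Put $C^j=R(U^j)_{[k]}$. Every cycle of positive degree in $C^{j-1}$ is a boundary in $C^j$.

Suppose that $j\ge1$ and that $g$ is a chain map on $C^j$ vanishing in degrees above $j$. This holds at the start, with $j=2d$. Then $g$ vanishes on the boundaries of degree $j$ in $C^j$, and hence on the cycles of degree $j$ in $C^{j-1}$. So on the degree $j$ part of $C^{j-1}$ it factors through $\partial$. By injectivity of the target, it equals $h_j\partial$ there, for an equivariant map $h_j$ defined on the whole degree $j-1$ part.

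Extend $h_j$ by zero to the other degrees, and replace $g$ on $C^{j-1}$ by $g-\partial h_j-h_j\partial$. The new map vanishes in degrees above $j-1$. Continuing down to $C^0$ gives a chain map $g'$ that vanishes in positive degrees. Such a map also vanishes on boundaries.
\end{proof}

\begin{lemma}\label{lem:map}
Let $0\le k<d$, and let $U$ be a symmetric system of order at most $k$ and size $O(r)$. There are a list $\mathbf y$ of length $O(r)$, with all $a_i\le k$, and a map of algebras $R(U)\to Y(\mathbf y)$ that extends the inclusion $\T\subseteq\hT$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ take the empty list. For $k\ge1$, let $U^-$ be $U$ with $U_{[k]}$ replaced by $0$. Apply Lemma~\ref{lem:ghost} to $U^-$, and apply the induction hypothesis to the enlarged system. By restriction we get a map of algebras $g:R(U^-)\to Y(\mathbf y)$, with $g=g'+\partial h+h\partial$ on $R(U^-)_{[k]}$.

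Let $Z\subseteq R(U^-)_{[k]}$ be the subcomplex of chains whose coefficients all lie in $U_{[k]}$. Then $W_{[k]}=\xi_{[k]}Z$. By (R1) and (R2), we can extend $g$ to $R(U)$ once we have an equivariant $H$ with $g=\partial H+H\partial$ on $Z$: we send $\xi_{[k]}\zeta$ to $H\zeta$.

In degree zero, $g'|_Z$ factors through $H_0(Z)$, a quotient of $U_{[k]}$. Embed $H_0(Z)$ in a free $K[S_k]$-module $I$ of rank $O(r)$. By injectivity, the map $H_0(Z)\to\hT_{[k]}$ extends to $I$. Append the images of the free generators of $I$ to the list $\mathbf y$. They are now boundaries, so the map $I\to\hT_{[k]}$ lifts equivariantly through $\partial$.

Let $h'$ be this lift composed with $Z_0\to H_0(Z)\to I$, and let it be zero in positive degrees. Then $g'=\partial h'+h'\partial$ on $Z$, and we take $H=h+h'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Let $K$ be an extension of $\F_p$ of degree $t=O(\log r)$ with $|K|\ge r^{C'}$. Take a partition rank decomposition of $T$ and one factor from each term. These factors generate a symmetric system $U$ of order at most $d-1$ and size $O(r)$, and $T$ is a boundary in $R(U)_{[d]}$.

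Let $U^+$ be given by Lemma~\ref{lem:ghost} with $k=d$, and let $g:R(U^+)\to Y(\mathbf y)$ be given by Lemma~\ref{lem:map}. Since $T$ is a boundary of degree zero,
\[
T=g(T)=g'(T)+\partial h(T)=\partial h(T).
\]
The chain $h(T)$ is invariant because $T$ is. So Lemma~\ref{lem:target}(3) applies, with $s=O(r)$ and all $a_i<d$.

The terms with $ka_i<d$ are reducible. The others are scalar multiples of $\gamma_k(u_i)$ with $k\ge2$. By (D3), each of these is reducible or a scalar multiple of a form $\gamma_p(u)$, and the second case occurs only if $p\mid d$. Scalars can be moved inside $\gamma_p$, since $K$ is perfect. By (D1), $T$ is therefore the sum over $K$ of $O(r)$ reducible forms and at most one form $\gamma_p(u)$.

To descend, let $\kappa_1,\dots,\kappa_t$ be a basis of $K$ over $\F_p$. Apply entrywise an $\F_p$-linear map $\tau:K\to\F_p$ with $\tau(1)=1$. If $\alpha=\sum_l\kappa_l\alpha_l$, then $\tau(\alpha*\beta)=\sum_l\alpha_l*\tau(\kappa_l\beta)$, a sum of $t$ reducible forms. If $u=\sum_l\kappa_lv_l$, then using (D1) twice shows that $\tau(\gamma_p(u))$ equals $\gamma_p(\sum_l\tau(\kappa_l^p)v_l)$ plus $O(t^2)$ reducible forms. The total is $O(rt+t^2)=O(r\log r)$.
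\end{proof}

\section{From symmetric forms to polynomials: proof of Theorem~\ref{thm:rank}}\label{sec:bias}

Let $\Int_k$ be the group of integer-valued polynomials on $\Z^n$ of degree at most $k$. It has the basis $B_a(x)=\prod_i\binom{x_i}{a_i}$, where $|a|=\sum_ia_i\le k$.

The \emph{top form} of $f\in\Int_k$ is $D_{h_1}\cdots D_{h_k}f$ reduced modulo $p$. It is an element of $\Gamma^k$ over $\F_p$. The top forms $x^{[a]}$ of the $B_a$ with $|a|=k$ are a basis of $\Gamma^k$. In particular every symmetric form has a \emph{lift} to $\Int_k$. If $f$ and $g$ have top forms $\alpha$ and $\beta$, then $fg$ has top form $\alpha*\beta$ and $\binom fl$ has top form $\gamma_l(\alpha)$.

A \emph{phase} is a finite sum $M=\sum_ac_aB_a$ with $c_a\in\Z[1/p]/\Z$. It is a periodic function on $\Z^n$. Write $e(M)=e^{2\pi iM}$, and let $\bias(M)$ be the mean of $e(M)$ over a period. The \emph{degree} of $M$ is the largest $|a|$ with $c_a\ne0$. Its \emph{weight} is the largest value of $p^i|a|$ over the $a$ for which $c_a$ has order $p^{i+1}$. The weight of a sum is at most the largest weight of a summand, and $f/p^{i+1}$ has weight at most $p^i\deg f$.

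Suppose that $M$ has degree at most $k$ and that $p^{i+1}c_a=0$ whenever $|a|=k$. Put
\[
T_{k,i}(M)=\sum_{|a|=k}(p^{i+1}c_a\bmod p)\,x^{[a]}\in\Gamma^k,
\]
where $p^{i+1}c_a$ is computed from any rational representative of $c_a$. Then
\begin{equation}\label{eq:CS}
\bias(T_{k,i}(M))\ge|\bias(M)|^{2^k}.
\end{equation}
Indeed, by $k$ applications of Cauchy--Schwarz, the right side is at most the mean of $e(D_{h_1}\cdots D_{h_k}M)$. This mean is the probability over $h_1,\dots,h_{k-1}$ that the derivative vanishes for all $h_k$. That event implies $T_{k,i}(M)(h_1,\dots,h_{k-1},\cdot)=0$, which has probability $\bias(T_{k,i}(M))$.

\begin{lemma}[Bias passes to the lowest digit]\label{lem:digit}
Let $d=p^jm$ with $j\ge1$, let $f\in\Int_m$ have top form $u$, and let $c$ be an integer prime to $p$. Suppose that $M=cf/p^{j+1}+M_1$, where $M_1$ has weight less than $d$, and that $|\bias(M)|\ge p^{-r}$ with $r\ge2$. Then $\bias(u)\ge p^{-\Ot(r)}$.
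\end{lemma}

\begin{proof}
Let $k$ be the degree of $M_1$, so $k<d$. Suppose first that $k\le m$. The weight bound shows that the coefficients of $M_1$ in degree $m$ have order at most $p^j$. Hence $T_{m,j}(M)=cu$, and~\eqref{eq:CS} finishes the proof.

Now suppose that $k>m$. Let $p^{i+1}$ be the largest order of a coefficient of $M_1$ in degree $k$, so that $p^ik<d$. By~\eqref{eq:CS} and Theorems~\ref{thm:CY} and~\ref{thm:sym},
\[
T_{k,i}(M)=\sum_{l=1}^s\alpha_l*\beta_l+\gamma_p(v),\qquad s=\Ot(r),
\]
where the last term is absent unless $p\mid k$. Lift $\alpha_l,\beta_l,v$ to $f_l,g_l,w$, and put
\[
N=\frac1{p^{i+1}}\Big(\sum_lf_lg_l+\binom wp\Big).
\]
This phase has degree at most $k$ and weight at most $p^ik<d$. The coefficients of $M_1-N$ in degree $k$ have order at most $p^i$.

The function $e(N)$ depends only on the $f_l$ and $g_l$ modulo $p^{i+1}$ and on $w$ modulo $p^{i+2}$. Its Fourier expansion in these residues has $p^{O(s+1)}$ terms, with coefficients of modulus at most one. Each term is a multiple of some $e(N')$, where
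\[
N'=\frac{\sum_l(a_lf_l+b_lg_l)}{p^{i+1}}+\frac{c'w}{p^{i+2}}
\]
with integers $a_l,b_l,c'$. Every such $N'$ has degree less than $k$. Its weight is at most $p^ik<d$, because $\deg w\le k/p$. Since $e(M)=e(M-N)e(N)$, some $N'$ satisfies $|\bias(M-N+N')|\ge p^{-\Ot(r)}$.

Replace $M_1$ by $M_1-N+N'$. The hypotheses still hold, with $\Ot(r)$ in place of $r$, and the pair $(k,i)$ has decreased lexicographically. After $O(1)$ repetitions we reach the first case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Lift $P$ to a polynomial with integer coefficients and degree at most $d$, and let $T\in\Gamma^d$ be its top form. We claim that for every $j\ge1$,
\begin{equation}\label{eq:j}
T=\sum_{l=1}^s\alpha_l*\beta_l+\gamma_{p^j}(u),\qquad s=\Ot(r),
\end{equation}
where the summands $\alpha_l*\beta_l$ are reducible and the last term is absent unless $p^j\mid d$. For $j=1$ this follows from~\eqref{eq:CS} and Theorems~\ref{thm:CY} and~\ref{thm:sym}, with $s=O(r\log r)$.

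Assume~\eqref{eq:j} with $d=p^jm$. Lifting $\alpha_l,\beta_l,u$ to $f_l,g_l,f$, we get
\[
P\equiv\sum_lf_lg_l+\binom f{p^j}+f'\pmod p,\qquad f'\in\Int_{d-1}.
\]
Vandermonde's identity gives $\binom{y+p^j}{p^j}\equiv\binom y{p^j}+1\pmod p$. So $y\mapsto\omega^{\binom y{p^j}}$ is a combination of characters $e(cy/p^{j+1})$ with $c\equiv1\pmod p$. Expand $\omega^{\sum f_lg_l}$ in characters of the residues of the $f_l$ and $g_l$ as well. We find a phase $cf/p^{j+1}+f''/p$, with $p\nmid c$ and $f''\in\Int_{d-1}$, whose bias has modulus at least $p^{-\Ot(r)}$. By Lemma~\ref{lem:digit}, $\bias(u)\ge p^{-\Ot(r)}$.

If $m=1$, then $u$ is a linear form with nonzero bias, so $u=0$. Otherwise, Theorems~\ref{thm:CY} and~\ref{thm:sym} write $u$ as a sum of $\Ot(r)$ reducible forms and, if $p\mid m$, a form $\gamma_p(u')$. By (D1) and (D2), $\gamma_{p^j}(u)$ is then a sum of $\Ot(r)$ reducible forms and possibly $\gamma_{p^j}(\gamma_p(u'))$. The last form equals $c'\gamma_{p^{j+1}}(u')=\gamma_{p^{j+1}}(c'u')$ for some $c'\in\F_p$. This proves~\eqref{eq:j} for $j+1$.

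After $O(1)$ steps the last term is absent, so $T=\sum_{l\le s}\alpha_l*\beta_l$ with $s=\Ot(r)$. If $p\nmid d$, this already holds for $j=1$.

It remains to return to polynomials on $\F^n$. Define a linear map
\[
\phi:\bigoplus_k\Gamma^k\to\F[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)
\]
by $\phi(x^{[a]})=\prod_ix_i^{a_i}/a_i!$ if all $a_i<p$, and $\phi(x^{[a]})=0$ otherwise. It is a ring homomorphism, because $x^{[a]}*x^{[b]}=\prod_i\binom{a_i+b_i}{a_i}x^{[a+b]}$. Write $P$ with all individual degrees below $p$. Then $\phi(T)$ is its homogeneous part of degree $d$.

Let $Q_l$ and $R_l$ be homogeneous polynomials representing $\phi(\alpha_l)$ and $\phi(\beta_l)$. Every monomial of degree $d$ in $P-\sum_lQ_lR_l$ is divisible by some $x_i^p$. Since $x_i^p=x_i$ on $\F$, the function $P'=P-\sum_lQ_lR_l$ has degree at most $d-1$.
\end{proof}

Finally we verify the lower bound mentioned in Section~2. Let $P$ be a sum of $t$ products of $d$ variables, with all variables distinct. Then $\bias(P)\ge p^{-t}$. Its top form $T$ is a direct sum of $t$ nonzero multilinear forms, so
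\[
\bias(T)\le\big(1-(1-1/p)^{d-1}\big)^t\le p^{-\Omega(t)}.
\]
If $\rank_{d-1}(P)=s$, then a Fourier expansion gives a polynomial $Q$ of degree less than $d$ with $|\bias(P-Q)|\ge p^{-s/2}$. By~\eqref{eq:CS}, $\bias(T)\ge p^{-2^{d-1}s}$. Hence $s=\Omega(t)$.

\end{document}
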